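\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\db}{\bar\partial_b}
\newcommand{\C}{\mathbb C}
\newcommand{\cone}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\epsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\WF}{\operatorname{WF}'}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{maintheorem}{Main Theorem}[section]
\newtheorem{theorem}[maintheorem]{Theorem}
\newtheorem{proposition}[maintheorem]{Proposition}
\newtheorem{lemma}[maintheorem]{Lemma}
\newtheorem{corollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[maintheorem]{Definition}
\newtheorem{remark}[maintheorem]{Remark}

\begin{document}
\title[Regularity for $\db$ and embeddability]{Simultaneous Sobolev regularity for $\db$\\ and embeddability of\\ weakly pseudoconvex CR manifolds}
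\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

A CR manifold of hypersurface type is a manifold of dimension $2n-1$ with the kind of structure that a real hypersurface inherits from $\C^n$. It has $n-1$ antiholomorphic tangent directions, and differentiation along them is the operator $\db$. We ask two questions about compact, weakly pseudoconvex manifolds of this kind. How regular can a solution operator for $\db$ be? Are there enough CR functions to embed the manifold in a complex Euclidean space?

Work on the first question goes back to Kohn's weighted theory for domains \cite{K73}. Shaw \cite{Sh}, Boas and Shaw \cite{BS}, and Kohn \cite{K86} proved closed range for $\db$ on pseudoconvex boundaries. Nicoara \cite{N} treated embedded manifolds of any codimension and of dimension at least $5$, obtaining closed range in $H^s$ for $s\ge0$, smooth solutions, and finite dimensional cohomology. Dimension $3$ was settled by Kohn and Nicoara \cite{KN} together with Baracco \cite{Ba}. Harrington and Raich \cite{HR} relaxed pseudoconvexity in a fixed degree. Khanh and Raich \cite{KR} worked on abstract manifolds of dimension at least $5$ that carry a strongly CR plurisubharmonic function.

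In these Sobolev estimates the weight, and with it the solution operator, depends on $s$. One operator for all $s$ has been available under further geometric hypotheses, as in \cite{SZ,KR}. The canonical operators cannot be expected to serve in general, since for $\bar\partial$ on the worm domain they are irregular \cite{Bar,C96}. Whether one operator exists for $\bar\partial$ on every smooth bounded pseudoconvex domain is a question stated by Ehsani \cite{E}, whose preprints address domains in $\C^2$; see also \cite[\S5.2]{St}.

On the second question, Boutet de Monvel \cite{BdM} embedded all compact strongly pseudoconvex manifolds of dimension at least $5$. In dimension $3$, a strongly pseudoconvex manifold embeds exactly when $\db$ has closed range \cite{Bu,K86}. Christ \cite{C89} showed that closed range still suffices for $3$-manifolds of finite type. We know of no earlier embedding theorem for general weakly pseudoconvex manifolds.

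We start from the idea of \cite{K86,N}, which is to use the weights $e^{-t\lambda}$ and $e^{t\lambda}$ on the two halves of the characteristic set, and we add two ingredients. The first is a Mittag-Leffler argument. Kohn \cite{K77} used one to construct a smooth solution; we run it in an algebra of operators, where the required approximation comes from averaging over the group $\Lambda^{ir}$. The second is a version of the logarithmic poles of H\"ormander's $L^2$ method \cite{H90}, smoothed at a scale that depends on the frequency. These weights take the place of the local peak functions of \cite{BdM}, which need not exist at weakly pseudoconvex points.

\begin{maintheorem}\label{main}
Let $M$ be a compact, weakly pseudoconvex CR manifold of dimension $2n-1\ge3$, not assumed to be embedded.
\begin{enumerate}
\item[(i)] $M$ has a smooth CR embedding in a complex Euclidean space if and only if it satisfies the following condition:

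\noindent{\rm(H)} $M$ carries a strongly CR plurisubharmonic function and, if $n=2$, the range of $\db$ on functions is closed in $L^2$.
\end{enumerate}
Suppose that these equivalent conditions hold. Then there are linear operators $K$ and $\Pi$ on $(p,q)$ forms with distribution coefficients, for all $0\le p\le n$ and $0\le q\le n-1$, with the following properties.
\begin{enumerate}
\item[(ii)] $K$ lowers $q$ by one, $\Pi$ preserves $q$, and
$$I=\db K+K\db+\Pi,\qquad \db\Pi=\Pi\db=0,\qquad \Pi^2=\Pi.$$
\item[(iii)] $K$, $\db K$, $K\db$ and $\Pi$ are bounded on $H^s$ for every real $s$.
\item[(iv)] In every degree, $\db$ has closed range in each $H^s$, in $C^\infty$ and in $\mathcal D'$. A closed form $\alpha$ is exact if and only if $\Pi\alpha=0$, and then $\db K\alpha=\alpha$.
\item[(v)] For $1\le q\le n-2$, $\Pi$ has finite rank and a smooth kernel. Its range is isomorphic to the $\db$ cohomology with coefficients in $C^\infty$, in $\mathcal D'$, or in any $H^s$.
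\end{enumerate}
\end{maintheorem}

The new content of (i) is that (H) suffices for embedding; its necessity for $n=2$ is Baracco's theorem. In particular, the abstract and the embedded forms of Nicoara's theorem apply to exactly the same manifolds. In (ii)--(iv) the operators do not depend on $s$, lose no derivatives, and cover the extreme degrees and negative $s$. For $p=q=0$, $\Pi$ is a projection onto the CR functions that preserves every Sobolev space. No gain of derivatives is possible in general (Remark~\ref{sharp}). As in \cite{N}, pseudoconvexity means that the Levi form has one sign on all of $M$, and we do not attempt to weaken this. The case $s\ge-\frac12$ of (iii) answers the question for domains in all dimensions.

\begin{corollary}\label{domains}
Let $\Omega\subset\C^n$, $n\ge2$, be a bounded pseudoconvex domain with smooth boundary, and let $1\le q\le n$. There is a linear operator $S$ on the $\bar\partial$-closed $(0,q)$ forms in $L^2(\Omega)$ such that $\bar\partial Sf=f$ and $\|Sf\|_{H^s(\Omega)}\le C_s\|f\|_{H^s(\Omega)}$ for all $s\ge0$.
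\end{corollary}

Section~\ref{notation} fixes notation, and Section~\ref{psh} constructs the functions that enter the weights. The main estimate is in Section~\ref{micro}. From it we build $K$ and $\Pi$ in Section~\ref{reg} and the embedding in Section~\ref{embed}. Section~\ref{higher} finishes the case $n=2$, $p>0$, and proves the corollary. The last two sections serve as appendices, one stating the G{\aa}rding inequality and the other containing two symbol computations.

\section{Definitions and Notation}\label{notation}

Throughout, $M$ is a smooth compact manifold of dimension $2n-1\ge3$ without boundary. Its CR structure is an involutive subbundle $T^{1,0}\subset\C TM$ of rank $n-1$ that meets its conjugate $T^{0,1}$ only in zero.

\begin{definition}
$M$ is \emph{weakly pseudoconvex} if there is a global, purely imaginary vector field $T$, transverse to $T^{1,0}\oplus T^{0,1}$, such that the Levi form $c=(c_{jk})$ is positive semi-definite. Here, for a local frame $L_1,\dots,L_{n-1}$ of $T^{1,0}$,
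\begin{equation}\label{bracket}
[L_j,\bar L_k]=c_{jk}T+\sum_l\big(\kappa^l_{jk}L_l-\overline{\kappa^l_{kj}}\,\bar L_l\big).
\end{equation}
\end{definition}

Choose a metric for which $T^{1,0}$, $T^{0,1}$ and $T$ are mutually orthogonal and $|T|=1$. We use orthonormal frames $L_j$, with duals $\omega_j$.

A \emph{CR bundle} is a Hermitian vector bundle $F$ with an operator $\db$ on $F$-valued $(0,q)$ forms that obeys the Leibniz rule and $\db^2=0$. The $(p,q)$ forms correspond to $F=\Lambda^{p,0}$, the $p$-th exterior power of the annihilator of $T^{0,1}$. We fix $F$, let operators act on all degrees at once, and call $q$ the degree. In orthonormal frames, with $e_j=\bar\omega_j\wedge{}$,
$$\db=\sum_je_j\bar L_j+\text{terms of order zero},\qquad e_je_k^*+e_k^*e_j=\delta_{jk}.$$
On a space of distributions, the domain of $\db$ consists of all $u$ such that $u$ and $\db u$ lie in that space. Let $\Lambda=(I+\nabla^*\nabla)^{1/2}$ for a connection that preserves the degree. Put $\|u\|_s=\|\Lambda^su\|$, where $\|\cdot\|$ is the $L^2$ norm. The powers of $\Lambda$ are classical pseudodifferential operators with scalar principal symbols \cite{Se}.

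Let $\xi_T=\xi(iT)$ be the symbol of $T$. The nonzero covectors annihilating $T^{1,0}\oplus T^{0,1}$ form the characteristic set $\Sigma=\Sigma^+\cup\Sigma^-$, where $\pm\xi_T>0$ on $\Sigma^\pm$. The two halves lie in the cones $\cone^\pm=\{\pm\xi_T>|\xi|/2\}$. Fix the numbers
$$\delta=\tfrac3{10},\qquad \eta=\tfrac1{20},\qquad\text{so that}\quad \tfrac14<\delta<\tfrac13,\quad 3\delta-1=-2\eta.$$
We write $S^r$ for the symbol class $S^r_{1,\delta}$ and $\Psi^r$ for the corresponding operators; see \cite{Ku,Shu} for their calculus. Successive terms in the expansion of a product drop in order by $1-\delta$. The set $\WF(A)$ is the complement of the largest open cone on which $A$ is smoothing.

We fix classical operators $\psi^\pm$ of order zero, which preserve the degree and have scalar principal symbols, such that $\WF(\psi^\pm)\subset\cone^\pm$ and $I-\psi^\pm$ is smoothing near $\Sigma^\pm$.

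\section{CR Plurisubharmonicity}\label{psh}

For a smooth real function $f$, put
\begin{equation}\label{hess}
f_{jk}=\tfrac12\Big(L_j\bar L_kf+\bar L_kL_jf+\sum_l\big(\kappa^l_{jk}L_lf+\overline{\kappa^l_{kj}}\,\bar L_lf\big)\Big).
\end{equation}
This is the matrix of a Hermitian form $f(L,\bar L)$ on $T^{1,0}$, namely $\frac12(\partial_b\db-\db\partial_b)f$.

\begin{definition}[\cite{N}]
A smooth real function $\lambda$ on $M$ is \emph{strongly CR plurisubharmonic} if $(\lambda_{jk}+A_0c_{jk})\ge\gamma I$ on $M$ for some constants $A_0,\gamma>0$.
\end{definition}

If $\db g=0$, then \eqref{bracket} and \eqref{hess} give
\begin{equation}\label{modsq}
(|g|^2)_{jk}=L_jg\,\overline{L_kg}+c_{jk}\Re(g\,T\bar g).
\end{equation}
Hence the sum of the squared moduli of the components of a CR embedding is strongly CR plurisubharmonic, as shown in \cite{N}.

Before $M$ is embedded we have only formal CR coordinates. We need the following normalization of them.

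\begin{lemma}\label{coords}
Near each $x_0\in M$ there are smooth functions $Z=(z_1,\dots,z_{n-1},w)$, vanishing at $x_0$, such that:
\begin{enumerate}
\item[(i)] $\db Z$ vanishes to infinite order at $x_0$;
\item[(ii)] $dw(x_0)\in\Sigma^+$, and $x=(z,y)$ with $y=\Re w$ is a coordinate system;
\item[(iii)] $h=\Im w$ satisfies $-C|x|^4\le h\le C|x|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By formal integrability there are $n$ functions with independent differentials that satisfy (i); see \cite{BdM}. Their differentials at $x_0$ span the annihilator of $T^{0,1}$, so a linear change gives (ii), and then $h=O(|x|^2)$.

A real homogeneous polynomial made of monomials $z^\alpha y^j$ and $\bar z^\alpha y^j$ has the form $\Im\Phi(z,y)$ for a holomorphic polynomial $\Phi$. Replace $w$ by $w-\Phi(z,w)$, first in degree $2$ and then in degree $3$. We obtain $h=h_2+h_3+O(|x|^4)$, where every monomial of the homogeneous parts $h_2$, $h_3$ contains both a $z$ and a $\bar z$. In particular $h_y=O(|x|^2)$.

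The fields $\bar L'_j=\partial_{\bar z_j}-ih_{\bar z_j}(1+ih_y)^{-1}\partial_y$ annihilate $Z$, so they span $T^{0,1}$ up to errors that are flat at $x_0$. They satisfy
$$[L'_j,\bar L'_k]=2\big(h_{z_j\bar z_k}+O(|x|^2)\big)(-i\partial_y).$$
By (ii), $-i\partial_y$ is a positive multiple of $T$ modulo $T^{1,0}\oplus T^{0,1}$. Thus $(h_{z_j\bar z_k})\ge-C|x|^2I$. After a linear change of $z$ we may therefore write $z=(z',z'')$ and $h_2=|z'|^2$.

The complex Hessian of $h_3$ in $z''$ is linear in $x$ and bounded below by $-C|x|^2I$, so it vanishes. Given the form of the monomials of $h_3$, this forces $h_3(0,z'',y)=0$. Therefore
$$h\ge|z'|^2-C|z'||x|^2-C|x|^4\ge-C'|x|^4.\qedhere$$
\end{proof}

Fix distinct points $x_1,\dots,x_J$ with such coordinates $Z^1,\dots,Z^J$. Let $\varrho$ be a smooth function that equals $|Z^\nu|^2$ near $x_\nu$ and is positive away from these points. On $T^*M$ put
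$$\sigma=(1+|\xi|^2)^{-\delta/2},\qquad d=(\varrho+\sigma^2)^{1/2}.$$
Then $\sigma\le d\le C$ and $|\nabla\varrho|\le Cd$. The next lemma bounds the Hessian of $\log d^2$ from below.

\begin{lemma}\label{log}
There are $\gamma',C>0$ such that, for all unit vectors $L\in T^{1,0}$,
$$\frac{\varrho(L,\bar L)}{d^2}-\frac{|L\varrho|^2}{d^4}\ge\gamma'\frac{\sigma^2}{d^4}-C\,\frac{c(L,\bar L)}{\sigma}-C.$$
\end{lemma}

\begin{proof}
Away from the points $x_\nu$, $d$ is bounded below and the claim is clear. Near $x_\nu$, formula \eqref{modsq} holds for the components of $Z=Z^\nu$ up to flat errors. Hence
$$\varrho(L,\bar L)\ge|LZ|^2-C|x|\,c(L,\bar L)-C|x|^2,\qquad |L\varrho|^2\le|LZ|^2\varrho+C|x|^4.$$
Now use $|x|\le Cd$, $d^2-\varrho=\sigma^2$, and the fact that $|LZ|$ is bounded below.
\end{proof}

\section{Microlocalization Result}\label{micro}

Let $\lambda$ be strongly CR plurisubharmonic. Choose a classical operator $\psi_1$ of order zero, preserving the degree and with scalar principal symbol, such that $I-\psi_1$ is smoothing on $\cone^+$ and $\psi_1$ is smoothing on $\cone^-$. Following the construction of the norm in \cite{N}, put
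$$W_t=\psi_1^*e^{-t\lambda}\psi_1+(I-\psi_1)^*e^{t\lambda}(I-\psi_1).$$
This operator is elliptic and positive definite, so its inverse is also classical of order zero. Modulo operators smoothing on $\cone^\pm$, it equals $e^{\mp t\lambda}$.

Fix an integer $m\ge0$, and set
$$a=\tfrac{11}{20}m,\qquad E=\varrho+\Lambda^{-2\delta},\qquad W=W_t\Lambda^{-a}E^{-m},\qquad D=W\db W^{-1}.$$
The invertibility of $E$ is part of Lemma~\ref{structure} below. The construction of $K$ uses $m=0$, and the embedding uses a large $m$. Note that $D^2=0$. Let $Q(u)=\|Du\|^2+\|D^*u\|^2$. Constants $C$ may depend on $m$ and $\varrho$ but not on $t$, while $C_t$ may also depend on $t$.

We call the sign $+$ \emph{admissible} in degree $q$ if $q\ge1$. We call the sign $-$ admissible if $q\le n-2$ and $m=0$. The main estimate reads as follows.

\begin{proposition}\label{estimate}
Let the sign $\pm$ be admissible in degree $q$. For all large $t$ there is $R_t\in\Psi^2$, smoothing on $\cone^\pm$, such that all forms $u\in H^2$ of degree $q$ satisfy
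$$t\|u\|^2\le C\,Q(u)+C_t\|u\|_{-\eta}^2+\Re(R_tu,u).$$
\end{proposition}

The proof rests on two lemmas, whose proofs are in Section~\ref{details}. Let $S^{r,r'}$ be the class of symbols satisfying
$$|\partial_x^\alpha\partial_\xi^\beta b|\le C_{\alpha\beta}\,d^{\,r'}\langle\xi\rangle^{r+\delta|\alpha|-|\beta|},$$
and let $\Psi^{r,r'}$ be the corresponding operators. Local statements refer to a coordinate patch with orthonormal frames, in which the volume is Lebesgue measure.

\begin{lemma}\label{structure}
\begin{enumerate}
\item[(i)] We have $\Psi^{r_1,r_1'}\Psi^{r_2,r_2'}\subset\Psi^{r_1+r_2,\,r_1'+r_2'}$ and $\varrho\in\Psi^{0,2}$. The operator $E$ is invertible on $C^\infty$ and on $\mathcal D'$, and $E^j\in\Psi^{0,2j}$ for all integers $j$.
\item[(ii)] $D-\db\in\Psi^\delta$.
\item[(iii)] Locally, modulo $\Psi^{-\eta}$ and operators smoothing on $\cone^\pm$, we have $D=\sum_je_jX_j+B$. Here $B\in\Psi^0$ is independent of $t$, and
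$$X_j=\bar L_j+\Op(\beta_j),\qquad \beta_j=m\,d^{-2}\bar L_j\varrho\pm t\,\bar L_j\lambda\in S^\delta.$$
\end{enumerate}
\end{lemma}

\begin{lemma}\label{commutator}
Modulo $\Psi^{-2\eta}$,
$$[X_j,X_k^*]=c_{kj}T+\Op(\Gamma_{kj})-\sum_l\big(\kappa^l_{kj}X_l^*+\overline{\kappa^l_{jk}}\,X_l\big)+B_{kj},$$
where $B_{kj}\in\Psi^0$ is independent of $t$. The matrix $\Gamma$ is Hermitian, lies in $S^{2\delta}$, and satisfies
$$\Gamma_{kj}=\pm2t\lambda_{kj}+2m\Big(\frac{\varrho_{kj}}{d^2}-\frac{L_k\varrho\,\bar L_j\varrho}{d^4}\Big)+O\Big(\frac{m\sigma^2}{d^3}\Big),$$
with a last term independent of $t$.
\end{lemma}

\begin{proof}[Proof of the main estimate]
By density we may take $u$ smooth. Call a term \emph{negligible} if it has the form $\Re(Au,u)$, where $A$ is the sum of an operator in $\Psi^{-2\eta}$ and an operator in $\Psi^2$ that is smoothing on $\cone^\pm$. The operator $A$ may depend on $t$.

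Take a partition of unity $\sum\zeta_\nu^2=1$ subordinate to coordinate patches. By Lemma~\ref{structure}(ii), $[D,\zeta_\nu]=\db\zeta_\nu\wedge{}$ modulo $\Psi^{\delta-1}$. Thus $\sum Q(\zeta_\nu u)\le2Q(u)+C\|u\|^2$ up to a negligible term. We may therefore suppose that $u$ is supported in a fixed compact subset of a patch.

Let $Q'(u)=\|\sum e_jX_ju\|^2+\|\sum e_j^*X_j^*u\|^2$. By Lemma~\ref{structure}(iii), $Q'(u)\le CQ(u)+C\|u\|^2$ up to a negligible term. Put
$$Y_j^+=X_j,\quad Y_j^-=X_j^*,\qquad e^+_{jk}=e_je_k^*,\quad e^-_{jk}=e_k^*e_j.$$
The anticommutation relations give, for either sign,
\begin{equation}\label{bochner}
Q'(u)=\sum_j\|Y_j^\pm u\|^2\pm\sum_{j,k}\big([X_j,X_k^*]\,e^\pm_{jk}u,u\big).
\end{equation}
If a Hermitian matrix $(g_{kj})$ is positive semi-definite, so is $\sum g_{kj}e^\pm_{jk}$. Moreover $\sum e^+_{jj}=q$ and $\sum e^-_{jj}=n-1-q$, so $\sum e_{jj}^\pm\ge1$ for an admissible sign.

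Insert Lemma~\ref{commutator} in \eqref{bochner}. In a term containing $\kappa$, move $X_l$ or $X_l^*$ across the inner product if necessary. The term is then at most $C\|Y_l^\pm u\|\|u\|+C\|u\|^2+C_t\|u\|^2_{-\eta}$, and the first sum in \eqref{bochner} absorbs the first of these. What remains is the matrix symbol
$$\pm(\xi_Tc+\Gamma)=\big(\pm\xi_T-\langle\xi\rangle^{2\delta}\big)c+\big(\pm\Gamma+\langle\xi\rangle^{2\delta}c\big),$$
contracted with $e^\pm_{jk}$.

On $\cone^\pm$ and for large $\xi$, the first summand agrees with a positive semi-definite symbol in $S^1_{1,0}$ that is independent of $t$. By Theorem~\ref{garding} it contributes at least $-C\|u\|^2$, up to a negligible term.

For the second summand, note that $\gamma'\sigma^2d^{-4}-C\sigma^2d^{-3}$ is bounded below. Lemmas~\ref{log} and~\ref{commutator} then give, for an admissible sign,
$$\pm\Gamma\ge(2\gamma t-C)I-(2tA_0+C\sigma^{-1})\,c.$$
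Since $\sigma^{-1}\le C\langle\xi\rangle^\delta$, the second summand is at least $(2\gamma t-C)I$ for large $\xi$. It lies in $S^{2\delta}$, so the error in Theorem~\ref{garding} has order $3\delta-1=-2\eta$. This summand therefore contributes at least $(2\gamma t-C)\|u\|^2-C_t\|u\|_{-\eta}^2$ for large $t$. Adding the two contributions proves the estimate.
\end{proof}

\section{Existence and Regularity Results for $\db$}\label{reg}

Regard $D$ as a closed operator on $L^2$, and let $\square=DD^*+D^*D$ be its self-adjoint Laplacian. As an element of $\Psi^2$, it is elliptic off $\Sigma$. For $0<\theta\le1$ let
$$P=\mathbf 1_{[0,\theta)}(\square),\qquad G=\square^{-1}(I-P).$$
These operators preserve the degree and commute with $D$ and $D^*$ on their domains. The operators $DG$, $D^*G$, $DD^*G$, $D^*DG$ and $\square^jP$ are bounded on $L^2$. By ellipticity,
\begin{equation}\label{ellP}
\chi P:L^2\to C^\infty\ \text{ is continuous whenever }\WF(\chi)\cap\Sigma=\emptyset.
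\end{equation}

Write $H^N_\pm$ for the forms that are microlocally $H^N$ at all nonzero covectors outside $\Sigma^\mp$. Thus $H^N_+\cap H^N_-=H^N$.

\begin{proposition}\label{regularity}
Fix $m$ and an integer $N\ge2$. For large $t$ the following hold in each degree $q$ in which the sign $\pm$ is admissible.
\begin{enumerate}
\item[(i)] $\psi^\pm P:L^2\to H^N$ is bounded, and $P(L^2)\subset H^N_\pm$.
\item[(ii)] Let $g\in L^2$ have degree $q$, and let $\square g=f_0+Df_1+D^*f_2$ with $f_0,f_1,f_2\in H^N_\pm$. Then $g$, $Dg$ and $D^*g$ lie in $H^N_\pm$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi=\psi^\pm$ and $A=\Lambda^N(I+\eps\Lambda^2)^{-N}$ for $0<\eps\le1$. These operators form a bounded family in $\Psi^N_{1,0}$, and each has order $-N$. Uniformly in $\eps$, conjugation by $A$ changes $\db$ by an operator of order zero, and changes an element of $\Psi^\delta$ by one of $\Psi^{2\delta-1}$. Indeed, $R=(I+\eps\Lambda^2)^{-1}$ satisfies $RBR^{-1}-B=\eps R[B,\Lambda^2]$ for any $B$, and $\eps R$ is bounded in $\Psi^{-2}_{1,0}$. By Lemma~\ref{structure}(ii),
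$$ADA^{-1}=D+B_1,\qquad AD^*A^{-1}=D^*+B_2,$$
where $\|B_iv\|+\|B_i^*v\|\le C\|v\|+C_t\|v\|_{-\eta}$. All constants in this proof are independent of $\eps$.

Suppose that $g\in L^2$ has degree $q$ and that $\square\psi g=h_0+Dh_1+D^*h_2$ with $h_i\in L^2$. Put $v=A\psi g\in H^N$. Apply $A$ to the equation and pair with $v$:
\begin{multline*}
\big((D^*+B_2)v,(D^*+B_1^*)v\big)+\big((D+B_1)v,(D+B_2^*)v\big)\\
=(Ah_0,v)+\big(Ah_1,(D^*+B_1^*)v\big)+\big(Ah_2,(D+B_2^*)v\big).
\end{multline*}
It follows that
$$Q(v)\le C\big(\|Ah_0\|\|v\|+\|Ah_1\|^2+\|Ah_2\|^2+\|v\|^2\big)+C_t\|v\|^2_{-\eta}.$$
Now apply Proposition~\ref{estimate} to $v$. The operator $R_tA\psi$ is smoothing, uniformly in $\eps$. We interpolate $\|v\|_{-\eta}$ between $\|v\|$ and $\|v\|_{-N}\le C\|g\|$. For large $t$ we obtain
\begin{equation}\label{apriori}
t\|v\|^2+Q(v)\le C\big(t^{-1}\|Ah_0\|^2+\|Ah_1\|^2+\|Ah_2\|^2\big)+C_t\|g\|^2.
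\end{equation}

To prove (i), take $g=Pf$, $h_1=h_2=0$, and
$$h_0=\psi P(\square Pf)+[\square,\psi]Pf.$$
Let $\mu_\eps<\infty$ be the norm of $A\psi P$ on $L^2$ in degree $q$. We have $\|\square Pf\|\le\|f\|$, and \eqref{ellP} applies to $[\square,\psi]$. Hence $\|Ah_0\|\le(\mu_\eps+C_t)\|f\|$, and \eqref{apriori} gives
$$t\mu_\eps^2\le Ct^{-1}\mu_\eps^2+C_t.$$
For large $t$, $\mu_\eps$ is thus bounded as $\eps\to0$. Together with \eqref{ellP}, this proves (i).

In (ii), ellipticity shows that $g$ is microlocally $H^{N+1}$ off $\Sigma$. Take $h_1=\psi f_1$, $h_2=\psi f_2$, and
$$h_0=\psi f_0+[\psi,D]f_1+[\psi,D^*]f_2+[\square,\psi]g.$$
All three lie in $H^N$, because $[\square,\psi]\in\Psi^1$ is smoothing near $\Sigma$. By \eqref{apriori}, the forms $v$, $AD\psi g=(D+B_1)v$ and $AD^*\psi g=(D^*+B_2)v$ stay bounded in $L^2$ as $\eps\to0$. This gives the asserted regularity near $\Sigma^\pm$.
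\end{proof}

For the rest of this section $m=0$, so that $W=W_t$ is invertible on every $H^s$. Let $\cB_N$ be the Banach algebra of operators bounded on $H^s$ for all $|s|\le N$. Let $\cA_N$ be the Banach space of operators $A$ that lower the degree by one and satisfy $A,\db A,A\db\in\cB_N$, with the sum of the three norms.

\begin{proposition}\label{finite}
If $n\ge3$, then $\db$ has closed range in $L^2$ in every degree, and the $L^2$ cohomology is finite dimensional for $1\le q\le n-2$. For any $n\ge2$, if $\db$ has closed range in $L^2$, then for each $N\ge2$ there is $K_N\in\cA_N$ with $\db K_N\db=\db$.
\end{proposition}

\begin{proof}
Take $t$ as in Proposition~\ref{regularity}, and first let $\theta=1$. For $1\le q\le n-2$ both signs are admissible. The projection $P$ then maps $L^2$ into $H^N$, so it has finite rank. If $n\ge3$, the nonzero spectrum of $\square$ in degrees $0$ and $n-1$ is contained in its spectrum in degrees $1$ and $n-2$. Thus $\square$ has no spectrum in some interval $(0,\theta)$, which proves the first assertion.

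Whenever the range is closed, we can choose such a $\theta\le1$. Then $P$ is the projection on $\ker\square$, and $DP=D^*P=0$. Let $f\in H^N$ have degree $q$. We claim that
$$DGf,\quad D^*Gf,\quad D^*DGf,\quad DD^*Gf$$
lie in $H^N_+$. The form $g=DGf$ has positive degree and satisfies $\square g=Df$. Proposition~\ref{regularity}(ii) therefore gives the claim for $DGf$ and $D^*DGf$. If $q=0$, the other two forms vanish. If $q\ge1$, then $Pf\in H^N_+$, and we use
$$\square Gf=f-Pf,\qquad DD^*Gf=f-Pf-D^*DGf.$$
Exchanging $D$ with $D^*$ and $q$ with $n-1-q$ shows in the same way that the four forms lie in $H^N_-$.

By the closed graph theorem, the four operators are bounded on $H^N$. They are permuted by taking adjoints, so duality and interpolation put them in $\cB_N$. Finally, $D^*GD=D^*DG$ and $D(D^*G)D=D$ on smooth forms. We can take $K_N=W^{-1}D^*GW$.
\end{proof}

It remains to remove the dependence on $N$. The next lemma uses the familiar Gaussian construction of analytic vectors for a one-parameter group.

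\begin{lemma}\label{runge}
For $N\ge1$, every $A\in\cA_N$ is the limit in $\cA_{N-1}$ of operators $A_\eps\in\bigcap_j\cA_j$.
\end{lemma}

\begin{proof}
For $X\in\cB_N$ write $X(r)=\Lambda^{ir}X\Lambda^{-ir}$. For real $r$ this is an isometric action on $\cB_N$. As a function with values in $\cB_{N-1}$, $X(r)$ is bounded and holomorphic for $|\Im r|<1$. Hence $\|X(r)-X\|_{\cB_{N-1}}\le C|r|\,\|X\|_{\cB_N}$ for real $r$.

Next let $B_r=\Lambda^{-ir}\db\Lambda^{ir}-\db$. Its derivative in $r$ is $i\Lambda^{-ir}[\db,\log\Lambda]\Lambda^{ir}$. The commutator has order zero, since $\log\Lambda$ has the scalar symbol $\log|\xi|$ modulo order $-1$. Thus $\|B_r\|_{\cB_N}\le C|r|$. We also have
\begin{equation}\label{conj}
\db\,A(r)=(\db A+B_rA)(r),\qquad A(r)\,\db=(A\db+AB_r)(r).
\end{equation}

Put $\phi_\eps(r)=(\pi\eps)^{-1/2}e^{-r^2/\eps}$ and $A_\eps=\int_{\mathbb R}\phi_\eps(r)A(r)\,dr$. The bounds above show that $A_\eps\to A$ in $\cA_{N-1}$. For real $s$,
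$$\Lambda^sA_\eps\Lambda^{-s}=\int_{\mathbb R}\phi_\eps(r+is)A(r)\,dr,$$
as one checks on matrix entries in an eigenbasis of $\Lambda$. The right side is bounded on $L^2$. By \eqref{conj}, so are its products with $\db$ on either side. Since $\Lambda^s\db\Lambda^{-s}-\db$ has order zero, $A_\eps$, $\db A_\eps$ and $A_\eps\db$ are bounded on $H^s$.
\end{proof}

\begin{proposition}\label{homotopy}
Let $M$ carry a strongly CR plurisubharmonic function, and let $F$ be a CR bundle. If $n=2$, assume that $\db$ on $F$ has closed range in $L^2$. Then parts (ii)--(v) of the Main Theorem hold for $F$-valued forms.
\end{proposition}

\begin{proof}
Call $X$ a \emph{partial inverse} if $\db X\db=\db$. Suppose that $X\in\cA_N$ is one, with $N\ge2$. Take $Y=K_{N+1}$ from Proposition~\ref{finite} and put $A=X-Y$, so that $\db A\db=0$. Define
$$X_\eps=Y+A_\eps-(Y\db)A_\eps(\db Y).$$
Then
$$\db X_\eps=\db Y+(\db A_\eps)(I-\db Y),\qquad X_\eps\db=Y\db+(I-Y\db)(A_\eps\db).$$
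Hence $X_\eps\in\cA_{N+1}$, and $X_\eps$ is a partial inverse. If $A_\eps$ is replaced by $A$, the three right sides become $X$, $\db X$ and $X\db$. By Lemma~\ref{runge}, $X_\eps\to X$ in $\cA_{N-1}$.

Starting from $K_2$, we obtain partial inverses $X^{(N)}\in\cA_N$ with
$$\|X^{(N+1)}-X^{(N)}\|_{\cA_{N-1}}\le2^{-N}.$$
They converge in every $\cA_j$ to a partial inverse $X$. It is bounded on all $H^s$, so it acts on $C^\infty$ and on $\mathcal D'$.

Put $K=(I-\db X)X$. Then $\db K=\db X$ and $K\db=(I-\db X)(X\db)$, so $K$ is a partial inverse in $\bigcap\cA_j$. Since $\db X$ is idempotent, $\db K^2\db=0$. Define $\Pi=I-\db K-K\db$. Then $\db\Pi=\Pi\db=0$ and $\Pi^2=\Pi+\db K^2\db=\Pi$. This proves (ii) and (iii).

In each of the spaces named in (iv), the range of $\db$ is the kernel of the continuous operator $I-\db K$. A closed form satisfies $\alpha=\db K\alpha+\Pi\alpha$. This proves (iv), and shows that $\Pi$ identifies the cohomology in each space with the image of that space under $\Pi$.

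For $1\le q\le n-2$, the space $\Pi(L^2)$ is finite dimensional by Proposition~\ref{finite}. It therefore equals its dense subspace $\Pi(C^\infty)$. Since $C^\infty$ is dense in every $H^s$, we get $\Pi(\mathcal D')=\Pi(C^\infty)$, and (v) follows.
\end{proof}

\begin{remark}\label{sharp}
Suppose that $M\subset\C^n$ contains an open piece of the hyperplane $\Im z_n=0$, and put $y=\Re z_n$. Let $\phi$ be a smooth function supported in that piece with $\db\phi\ne0$. The exact form $f_\tau=e^{i\tau y}\db\phi$ has $\|f_\tau\|_s\le C\tau^s$ as $\tau\to\infty$. Any solution of $\db u=f_\tau$ satisfies, for every real $r$,
$$\|\db\phi\|^2=(u,e^{i\tau y}\db^*\db\phi)\le C\tau^{-r}\|u\|_r.$$
So no solution operator is bounded from $H^s$ to $H^r$ with $r>s$.
\end{remark}

\section{The Embedding}\label{embed}

In this section $F$ is the trivial line bundle. We prove that the jets of global CR functions can be prescribed at finitely many points.

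\begin{proposition}\label{jets}
Assume {\rm(H)}. Let $x_1,\dots,x_J$ be distinct points with coordinates $Z^\nu$ as in Lemma~\ref{coords}. Let $\Phi_1,\dots,\Phi_J$ be holomorphic polynomials on $\C^n$, and let $l\ge0$ be an integer. Then there is a smooth CR function on $M$ with the same $l$-jet as $\Phi_\nu(Z^\nu)$ at each $x_\nu$.
\end{proposition}

\begin{proof}
Let $\mu=\sum\mu_\nu$, where $\mu_\nu$ is a linear functional of the $l$-jet at $x_\nu$, and suppose that $\mu$ annihilates all smooth CR functions. By finite dimensional duality, it suffices to prove that $\mu_\nu(\Phi(Z^\nu))=0$ for each $\nu$ and each polynomial $\Phi$. We take $\nu=1$ and drop the index from the coordinates.

Put $s=l+n$, so that $H^s\subset C^l$. For a smooth function $g$, the function $g-K\db g$ is smooth and CR by Proposition~\ref{homotopy}. By continuity,
\begin{equation}\label{mu1}
|\mu(g)|=|\mu(K\db g)|\le C\|\db g\|_s\qquad(g\in H^{s+1}).
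\end{equation}

Now take $m=20s$, so that $a=11s$, and put $N=a+s+1$. Fix $t$ as in Proposition~\ref{regularity}; from here on, constants may depend on $t$. Use the operators $D$, $P$, $G$ for this weight, with $\theta=1$. Write $\psi=\psi^+$ and $V=W^{-1}\in\Psi^{a,2m}\subset\Psi^a$.

At $x=x_\nu$ we have $d=\sigma$. For $|\alpha|\le l$, the symbol of $\partial^\alpha V$ at that point is therefore bounded by
$$C\langle\xi\rangle^{l+a-2m\delta}=C\langle\xi\rangle^{-n}.$$
This is square integrable on $\mathbb R^{2n-1}$. By Plancherel's theorem and density,
\begin{equation}\label{mu2}
|\mu(Vu)|\le C\|u\|\qquad(u\in H^N).
\end{equation}

\smallskip\noindent{\bf Step 1: test functions.} Let $\zeta$ be a cutoff function supported in $|x|<1$ and equal to $1$ on $|x|\le\frac12$. For large $\tau$ put
$$v_\tau=\zeta(\tau^{1/4}x)\,e^{i\tau w}\,\Phi(Z),\qquad f_\tau=W\db v_\tau.$$
We claim that, as $\tau\to\infty$,
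\begin{equation}\label{small}
f_\tau\to0\text{ in }L^2,\qquad \chi f_\tau\to0\text{ in }C^\infty\text{ whenever }\WF(\chi)\cap\Sigma^+=\emptyset.
\end{equation}

Write $e^{i\tau w}=e^{i\tau y}e^{-\tau h}$. For $|x|\le\tau^{-1/4}$, Lemma~\ref{coords}(iii) gives $e^{-\tau h}\le C$ and $\tau|\nabla h|\le C\tau^{3/4}$. Hence $|\partial^\beta e^{-\tau h}|\le C_\beta\tau^{3|\beta|/4}$ there. Since $\db Z$ is flat at $x_1$, it follows that, up to an error that is $O(\tau^{-\infty})$ in $C^\infty$,
$$\db v_\tau=k_\tau:=e^{i\tau w}\Phi(Z)\,\db\big[\zeta(\tau^{1/4}x)\big].$$
On the support of $k_\tau$, $\varrho$ is comparable to $\tau^{-1/2}$. Thus $\varrho^{-m}k_\tau=e^{i\tau y}b_\tau$, where
$$|\partial^\beta b_\tau|\le C_\beta\,\tau^{m/2+1/4+3|\beta|/4}.$$
Let $\xi^0=dy$. Integration by parts bounds the Fourier transform of $e^{i\tau y}b_\tau$, for every $j$, by
$$C_j\,\tau^{m/2+1/4}\big(1+\tau^{-3/4}|\xi-\tau\xi^0|\big)^{-j}.$$
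So, modulo $O(\tau^{-\infty})$, this form is concentrated at frequencies $\tau\xi^0+o(\tau)$, and its support shrinks to $x_1$. Because $(x_1,\xi^0)\in\Sigma^+$, the second claim in \eqref{small} follows. By Lemma~\ref{structure}(i), $W\varrho^m\in\Psi^{-a}$. Hence
$$\|Wk_\tau\|\le C\|e^{i\tau y}b_\tau\|_{-a}\le C\tau^{m/2+1/4-a}=C\tau^{1/4-s},$$
which proves the first claim.

\smallskip\noindent{\bf Step 2: correction.} Put $u_\tau=D^*Gf_\tau$. Then $u_\tau\to0$ in $L^2$. Since $Df_\tau=0$,
$$Du_\tau=\square Gf_\tau=f_\tau-Pf_\tau.$$
The form $f_\tau$ is smooth and has degree $1$, so Proposition~\ref{regularity} gives $\psi u_\tau\in H^N$. Therefore $g_\tau=v_\tau-V\psi u_\tau$ lies in $H^{s+1}$, and
$$W\db g_\tau=f_\tau-D\psi u_\tau=(I-\psi)f_\tau+\psi Pf_\tau-[D,\psi]D^*Gf_\tau.$$

Each term on the right tends to zero in $H^N$. For the first, this is \eqref{small}. For the second, it follows from Proposition~\ref{regularity}(i). The operator $[D,\psi]D^*$ in the third is smoothing near $\Sigma$. Off $\Sigma$ the operator $\square$ is elliptic, and $\square Gf_\tau=f_\tau-Pf_\tau$ tends to zero microlocally in $C^\infty$ by \eqref{small} and \eqref{ellP}. Since $Gf_\tau\to0$ in $L^2$, the elliptic estimate handles the third term.

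Applying $V$, we find that $\db g_\tau\to0$ in $H^s$. By \eqref{mu1} and \eqref{mu2},
$$|\mu(v_\tau)|\le C\|\db g_\tau\|_s+C\|u_\tau\|\longrightarrow0.$$
For large $\tau$, however, $\mu(v_\tau)=\mu_1(e^{i\tau w}\Phi(Z))$. This is a polynomial in $\tau$, because $w(x_1)=0$. It must vanish identically, and its value at $\tau=0$ is $\mu_1(\Phi(Z))$.
\end{proof}

\begin{proof}[Proof of part (i) of the Main Theorem]
Assume (H). By Proposition~\ref{jets}, smooth CR functions separate points, and at each point $n$ of them have the differentials $dZ_1,\dots,dZ_n$. By compactness, finitely many CR functions give an immersion of $M$. This map is injective on pairs near the diagonal, and finitely many more functions separate the remaining pairs. The resulting embedding sends $T^{1,0}$ into the bundle of $(1,0)$ vectors tangent to the image. That bundle has rank at most $n-1$, so the two agree.

Conversely, let $M$ be embedded. Then \eqref{modsq} provides a strongly CR plurisubharmonic function. For $n=2$ we apply Baracco's theorem \cite{Ba} to each component. It states that $\db$ has closed range in $L^2$ on every smooth, compact, connected, weakly pseudoconvex CR submanifold of hypersurface type of a complex Euclidean space.
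\end{proof}

\section{Forms of Type $(p,q)$ and Domains}\label{higher}

Proposition~\ref{homotopy} proves parts (ii)--(v) when $n\ge3$, and when $n=2$ and $p=0$. Once $M$ is embedded, $\Lambda^{p,0}$ is spanned at each point by exterior products of the differentials of the coordinate functions, and these are $\db$-closed. The next lemma therefore completes the proof of the Main Theorem.

\begin{lemma}
Let $n=2$ and assume {\rm(H)}. Let $\pi$ be a surjective bundle map from a trivial CR bundle onto a CR bundle $F$, with $\pi\db=\db\pi$. Then $\db$ on $F$ has closed range in $L^2$.
\end{lemma}

\begin{proof}
For any CR bundle, take $m=0$, $\theta=1$, $N=2$ and $t$ large. Put $K'=W^{-1}D^*GW$ and $P'=W^{-1}PW$. Then $I=K'\db+P'$ on the domain of $\db$ in degree $0$, and $I=\db K'+P'$ in degree $1$. By Proposition~\ref{regularity}(i), $(I-\psi^+)P'$ is compact in degree $0$. The same result, applied to the adjoint, shows that $P'\psi^+$ is compact in degree $1$. We use these facts for $F$ and for the CR bundle $\ker\pi$, giving $\psi^+$ the same principal symbol on all bundles.

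If the range is not closed, there are sections $u_j\perp\ker\db$ of $F$ with $\|u_j\|=1$ and $\db u_j\to0$. They tend weakly to zero, so $(I-\psi^+)u_j\to0$. Let $\varsigma$ be a smooth right inverse of $\pi$, and put $f_j=[\db,\varsigma]u_j$. The commutator is a bundle map into the $(0,1)$ forms with values in $\ker\pi$. Hence $f_j\to0$ weakly and $(I-\psi^+)f_j\to0$ in norm. It follows that $P'f_j\to0$.

The section $U_j=\varsigma u_j-K'f_j$ of the trivial bundle satisfies
$$\pi U_j=u_j,\qquad \db U_j=\varsigma\db u_j+P'f_j\to0.$$
By (H), the distance from $U_j$ to $\ker\db$ tends to zero. The same is then true of $u_j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{domains}]
Let $M=b\Omega$, and let $r$ be a defining function. For a $(0,q)$ form $g$ on $M$ with distribution coefficients, let $\iota g=\delta_0(r)\,\bar\partial r\wedge g$, where $\delta_0$ is the Dirac measure. The map $\iota$ into currents on $\C^n$ is injective, and $\bar\partial\iota g=-\iota\db g$.

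Suppose that $u$ and $\bar\partial u$ lie in $H^s(\Omega)$, with $s\ge0$. The normal derivative of the tangential part of $u$ is a combination of $\bar\partial u$, $u$, and tangential derivatives of $u$. By \cite[Appendix B.2]{H85}, that part has a trace $u_b\in H^{s-1/2}(M)$, which depends continuously on $u$ and $\bar\partial u$. It satisfies
\begin{equation}\label{jump}
\bar\partial(1_\Omega u)=1_\Omega\bar\partial u-\iota u_b.
\end{equation}

Let $f\in L^2(\Omega)$ be closed. By H\"ormander's theorem \cite{H90}, $f=\bar\partial u$ for some $u\in L^2(\Omega)$. Applying $\bar\partial$ to \eqref{jump} gives $f_b=\db u_b$, so $\db Kf_b=f_b$. (For $q=n$ we have $f_b=0$.) By \eqref{jump} for $f$, the compactly supported current
$$\tilde f=1_\Omega f-\iota Kf_b$$
is $\bar\partial$-closed on $\C^n$.

Let $\vartheta$ be the formal adjoint of $\bar\partial$. The operator $\bar\partial\vartheta+\vartheta\bar\partial$ is a constant multiple of the Laplacian; let $\mathcal E$ be its fundamental solution. Then $Sf=\vartheta(\mathcal E*\tilde f)|_\Omega$ solves $\bar\partial Sf=f$. For $s\ge0$, the volume potential maps $H^s(\Omega)$ to $H^{s+2}(\Omega)$, and the single layer potential maps $H^{s-1/2}(M)$ to $H^{s+1}(\Omega)$; see \cite{Mc}. Since $K$ is bounded on $H^{s-1/2}(M)$, the estimate follows.
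\end{proof}

\section{The G{\aa}rding Inequality}

We have used the sharp G{\aa}rding inequality for systems in the following form; see \cite[Chapter 3, \S4]{Ku} or \cite[\S18.6]{H85}.

\begin{theorem}\label{garding}
Let $0\le\delta'<1$, and let $b\in S^r_{1,\delta'}$ take values in the positive semi-definite Hermitian matrices. Then, for all test functions $u$,
$$\Re(\Op(b)u,u)\ge-C\|u\|^2_{(r-1+\delta')/2}.$$
\end{theorem}

Its two applications have $(r,\delta')=(1,0)$ and $(r,\delta')=(2\delta,\delta)$. In both, the symbol is first cut off to the coordinate patch and to large $\xi$, which changes the quadratic form only by a smoothing term.

\section{Details of the Symbol Computations}\label{details}

\begin{proof}[Proof of Lemma~\ref{structure}]
We have $|\nabla\varrho|\le Cd\le Cd^2\sigma^{-1}$, and higher derivatives of $\varrho$ are bounded by $C\le Cd^2\sigma^{-2}$. Hence $\varrho$, $\sigma^2$ and $d^2$ lie in $S^{0,2}$, and $\nabla\varrho\in S^{0,1}$. By the chain rule, $d^{\,r}\in S^{0,r}$ for all real $r$.

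Because $\sigma\le d\le C$, each $S^{r,r'}$ is contained in a class $S^{r''}$, and it contains all symbols of sufficiently negative order. The usual expansions for products and changes of variables therefore apply term by term. They give the product rule in (i). They also show that the symbol of the product is the product of the symbols modulo $S^{r_1+r_2-1+\delta,\,r_1'+r_2'}$.

The symbol of $E$ is $d^2I$ modulo $S^{-1,2}$. The Neumann series thus gives a two-sided parametrix in $\Psi^{0,-2}$ with leading symbol $d^{-2}I$. It follows that $E$ is Fredholm on $C^\infty$ and that its kernel in $\mathcal D'$ is smooth. Since $E$ is symmetric and positive, its kernel and cokernel vanish. The inverse differs from the parametrix by a smoothing operator. This proves (i).

Next,
$$E^{-m}\db E^m-\db=\sum_{j=0}^{m-1}E^{-j-1}[\db,E]E^j,\qquad [\db,E]=\db\varrho\wedge{}+[\db,\Lambda^{-2\delta}].$$
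The last commutator is classical of order $-2\delta$, so it lies in $\Psi^{0,2}$ and contributes an element of $\Psi^0$ to each summand. The term $\db\varrho\wedge{}$ contributes an element of $\Psi^{0,-1}\subset\Psi^\delta$. Its symbol is $d^{-2}\sum_ke_k\bar L_k\varrho$ modulo $S^{\delta-1,-1}\subset S^0$. Conjugation by $\Lambda^{-a}$ adds another element of $\Psi^0$. Thus $D_0=\Lambda^{-a}E^{-m}\db E^m\Lambda^a$ satisfies (ii) and (iii) with $t=0$.

Finally, $D=W_tD_0W_t^{-1}$. Since $W_t$ is classical with scalar principal symbol, (ii) follows. Modulo operators smoothing on $\cone^\pm$, $D$ equals $e^{\mp t\lambda}D_0e^{\pm t\lambda}$. This in turn equals $D_0\pm t\,\db\lambda\wedge{}$ modulo $\Psi^{\delta-1}$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{commutator}]
Modulo $\Psi^{2\delta-1}$ we have
\begin{equation}\label{adjoint}
X_k^*=-L_k+\Op(\bar\beta_k)+\phi_k,
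\end{equation}
where $\phi_k$ is a smooth function independent of $t$. The commutator of $X_j$ with an element of $\Psi^{2\delta-1}$ lies in $\Psi^{3\delta-1}=\Psi^{-2\eta}$, and so does $[\Op(\beta_j),\Op(\bar\beta_k)]$. Also, $[X_j,\phi_k]=\bar L_j\phi_k$ modulo $\Psi^{\delta-1}$.

For a vector field $Y=\sum y^\nu\partial_{x_\nu}$ and a symbol $\beta\in S^\delta$, we have $[Y,\Op(\beta)]=\Op(\widetilde Y\beta)$ modulo $\Psi^{\delta-1}$. Here
$$\widetilde Y=Y-\sum_{\mu,\nu}\xi_\nu\,(\partial_{x_\mu}y^\nu)\,\partial_{\xi_\mu}$$
is the lift of $Y$ to $T^*M$. Hence, modulo $\Psi^{-2\eta}$,
$$[X_j,X_k^*]=[L_k,\bar L_j]+\Op\big(\widetilde L_k\beta_j+\widetilde{\bar L}_j\bar\beta_k\big)+\bar L_j\phi_k.$$
Expand the bracket by \eqref{bracket}. Then eliminate $L_l$ by \eqref{adjoint}, and $\bar L_l$ by the definition of $X_l$. This gives the stated formula, with
$$\Gamma_{kj}=\widetilde L_k\beta_j+\widetilde{\bar L}_j\bar\beta_k+\sum_l\big(\kappa^l_{kj}\bar\beta_l+\overline{\kappa^l_{jk}}\,\beta_l\big).$$
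This matrix is Hermitian and lies in $S^{2\delta}$.

By \eqref{hess}, the part $\pm t\bar L_j\lambda$ of $\beta_j$ contributes $\pm2t\lambda_{kj}$. For the other part,
$$\widetilde L_k\Big(\frac{\bar L_j\varrho}{d^2}\Big)=\frac{L_k\bar L_j\varrho}{d^2}-\frac{L_k\varrho\,\bar L_j\varrho}{d^4}-\frac{\bar L_j\varrho\;\widetilde L_k\sigma^2}{d^4}.$$
The last term is $O(\sigma^2d^{-3})$, because $|\bar L_j\varrho|\le Cd$ and $|\widetilde L_k\sigma^2|\le C\sigma^2$. Adding the Hermitian conjugate expression and the terms with $\kappa$, and using \eqref{hess} again, gives the formula for $\Gamma$.
\end{proof}

\end{document}
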